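\documentclass[letterpaper,11pt,reqno]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\numberwithin{equation}{section}

\newtheorem{thmintro}{Theorem}
\renewcommand{\thethmintro}{\Alph{thmintro}}
\newtheorem{corintro}[thmintro]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{remark*}{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\eps}{\varepsilon}
\newcommand{\cT}{\mathcal T}
\newcommand{\cA}{\mathcal A}
\newcommand{\cU}{\mathcal U}
\renewcommand{\phi}{\varphi}

\title{Bernoulli geodesic flows on spheres and on stably parallelizable manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
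Let $M$ be a closed connected stably parallelizable manifold of dimension at least two. We construct a smooth Riemannian metric on $M$ whose geodesic flow is Bernoulli with respect to the Liouville measure and has nonzero Lyapunov exponents. In particular, every sphere, standard or exotic, carries an ergodic geodesic flow. The metric is assembled from explicit pieces joined along collars, and hyperbolicity is established by following Jacobi fields from piece to piece.
\end{abstract}
\maketitle

\section{Introduction}

The geodesic flow of a closed Riemannian manifold $M$ preserves the Liouville measure on the unit tangent bundle $T^1M$. It is ergodic when the curvature is negative \cite{An67}, but negative curvature forces $M$ to be aspherical. So does the Anosov property \cite{Kl74}, and so does nonpositive curvature, for which see the recent preprints \cite{LL26,RRW26}. It is an old problem to decide which other manifolds carry a smooth metric with ergodic geodesic flow. Donnay \cite{Do88} and Burns--Gerber \cite{BG89} found such metrics on the two-sphere and on other surfaces. Katok and Burns \cite{KB94} found them on all closed $3$-manifolds, and Burns and Gerber \cite{BG94} on products of manifolds of dimension at most three. None of these results reaches the spheres $S^n$ with $n\geq4$. Ergodic flows on spheres are known once one leaves the Riemannian class, for Finsler metrics \cite{Ka73} and for general volume preserving flows \cite{HPT04}.

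Our main result settles the problem for spheres and for a large class of manifolds containing them. A manifold is \emph{stably parallelizable} if $TM\oplus\R$ is trivial.

\begin{thmintro}[Theorem~\ref{thm:main}]\label{thmA}
Every closed connected stably parallelizable manifold of dimension $n\geq2$ has a $C^\infty$ Riemannian metric whose geodesic flow is Bernoulli, and hence ergodic and mixing, with respect to the Liouville measure. The Lyapunov exponents transverse to the flow are nonzero almost everywhere.
\end{thmintro}

\begin{corintro}\label{corB}
The following manifolds, when closed, connected and of dimension at least two, carry Bernoulli geodesic flows: standard and exotic spheres, Lie groups, embedded hypersurfaces of Euclidean space, and spin $4$-manifolds of signature zero.
\end{corintro}

\begin{corintro}\label{corC}
For each $n\geq4$, every finitely presented group is the fundamental group of a closed Riemannian $n$-manifold with Bernoulli geodesic flow.
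\end{corintro}

\begin{remark*}
We do not settle the problem for all closed manifolds. Our metrics are locally products of surfaces and lines, so their Pontryagin forms vanish, and the method cannot apply to $\mathbb{CP}^2$. We recall a construction for arbitrary manifolds being attributed to unpublished work of J.~Lohkamp. We know of no written proof and have not been able to check the attribution. To our knowledge, no proof has appeared for $S^n$ with $n\geq 4$.
\end{remark*}

\begin{remark*}
In its use of collars and Jacobi estimates, the proof resembles that of the Anosov extension theorem of Chen, Erchenko and Gogolev \cite{CEG}. They close up a manifold with boundary by attaching explicit collars, and they allow the pieces to have positive curvature. Hyperbolicity is proved by bounding $\mu_J=\langle J,J'\rangle/|J|^2$, for a Jacobi field $J$, at the exit from each piece in terms of its value at the entrance. Their construction does not prescribe the topology of the result. To prescribe it, we use two-dimensional pieces that contain conjugate points, and we spread these pieces along submanifolds of codimension two.

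Several ideas are borrowed. The focusing caps are those of \cite{Do88,BG89}, and they were placed along a link in \cite{KB94}. Flat metrics with singularities of codimension two go back to Gromov \cite{Gr87}. Our description of neutral Jacobi fields follows the theory of orthogonal cylindric billiards \cite{Sz94}. Proposition~\ref{prop:shift} is a form of the Mautner phenomenon, and Step~1 of the proof of Theorem~\ref{thm:criterion} is an infinitesimal version of Ballmann's flat half-plane argument \cite{Ba95}.
\end{remark*}

\subsection{Outline of the proof of Theorem~\ref{thmA}}
We immerse $M$ in $\R^{n+1}$ and replace it by the boundary of a union of small cubes in general position. The corners of this staircase are then rounded one at a time. At each step we change the ambient metric in the two directions normal to the corner, so that the rounded hypersurface acquires a product collar. In the end $M$ is a totally geodesic hypersurface. Its curvature is nonpositive outside finitely many sets of the form $(\text{cap})\times Y$, and $\langle J,J'\rangle$ does not decrease across these sets. We also arrange for one closed geodesic $\beta$ of rank one to miss the caps.

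The metric has large flat regions, so it is not clear that most geodesics are hyperbolic. A typical geodesic splits the tangent space into $m$ parallel summands that never interact along it, and we must show that $m=1$. By perturbing the speeds in the summands, we show that each summand can be flowed independently for all time. Together with the unstable manifold, these $m$ flows sweep out an $n$-dimensional leaf, to which any path avoiding the caps can be lifted. The lift of $\beta$ converges to $\pm\beta'$. This forces $m=1$, and it connects almost every orbit to the ergodic component of $\beta$.

\subsection{Organization}
Section~\ref{sec:prelim} recalls the tools from smooth ergodic theory, and Section~\ref{sec:appl} derives the corollaries. Section~\ref{sec:jacobi} introduces our class of metrics and proves the Jacobi estimate. Section~\ref{sec:round} constructs such a metric on $M$. Sections~\ref{sec:neutral} and~\ref{sec:leaves} study the neutral and the unstable directions. The proof is completed in Section~\ref{sec:final}.

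\section{Preliminaries}\label{sec:prelim}

\subsection{Jacobi fields}
Let $M$ be a closed Riemannian $n$-manifold with geodesic flow $\phi_t$, and let $\gamma_v$ be the geodesic with $\gamma_v'(0)=v$. We identify $\xi\in T_vTM$ with a Jacobi field $J$ along $\gamma_v$, so that $|\xi|^2=|J(0)|^2+|J'(0)|^2$ and $D\phi_t$ shifts the time. Put
\[
Q_J(t)=\langle J(t),J'(t)\rangle,\qquad Q(\xi)=Q_J(0).
\]
Then
\begin{equation}\label{eq:Q}
Q_J'=|J'|^2-\langle R(J,\gamma')\gamma',J\rangle .
\end{equation}
The Wronskian $\langle J_1,J_2'\rangle-\langle J_1',J_2\rangle$ of two Jacobi fields is constant. The following is the usual Riccati comparison.

\begin{fact}\label{fact:riccati}
Consider an $n$-dimensional space of Jacobi fields along a unit speed geodesic. Suppose that all Wronskians vanish and that no nonzero member has a zero in $[-\delta,0]$. Then its members satisfy $J'=U(t)J$ on $[-\delta,0]$, with $U(t)$ symmetric. If the curvature is at least $-k^2$, then $U(0)\leq k\coth(k\delta)$.
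\end{fact}

\subsection{Monotone quadratic forms}

\begin{theorem}[\cite{Wo85}]\label{thm:W}
Consider a measurable symplectic cocycle on $\R^d\oplus\R^d$, with integrable logarithmic norm, over an invertible transformation preserving a finite measure. Suppose that it never decreases the form $(x,y)\mapsto\langle x,y\rangle$, and that at almost every point some iterate strictly increases this form on all nonzero vectors. Then almost everywhere $d$ exponents are positive and $d$ are negative.
\end{theorem}

The next statement specializes results of Katok and Burns on contact flows. In it, $\xi$ ranges over perpendicular Jacobi fields.

\begin{theorem}[\cite{KB94}]\label{thm:KB}
\begin{enumerate}[label=(\alph*)]
\item Let $\cU\subset T^1M$ be open and connected. Suppose that $Q(D\phi_t\xi)\geq Q(\xi)$ whenever $t>0$, $\xi$ is based at $v$, and $v,\phi_tv\in\cU$. Suppose also that there is $\eps>0$ such that almost every $v\in\cU$ has times $t,t'>0$ with $\phi_tv,\phi_{-t'}v\in\cU$ and
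\[
Q(D\phi_t\xi)-Q(\xi)\geq\eps|\xi|^2,\qquad Q(\xi)-Q(D\phi_{-t'}\xi)\geq\eps|\xi|^2
\]
for all $\xi$ based at $v$. Then, up to a null set, $\cU$ lies in one ergodic component.
\item An ergodic geodesic flow whose transverse Lyapunov exponents are nonzero is Bernoulli.
\end{enumerate}
\end{theorem}

\subsection{Unstable manifolds}
We use two facts from Pesin theory, both valid in the presence of zero exponents \cite{BP07,PS89}. Let $E^u(v)$ be the sum of the Oseledets spaces with positive exponents.
\begin{enumerate}[label=(P\arabic*)]
\item Almost every $v\in T^1M$ lies on an injectively immersed manifold $W^u(v)$ tangent to $E^u(v)$, and $\phi_tW^u(v)=W^u(\phi_tv)$. As $t\to-\infty$, tangent vectors of $W^u(v)$ and distances within it decay exponentially. Up to a null set, $\{E^u\neq0\}$ is a countable union of compact \emph{Pesin sets}. Over each of them there is a continuous family of compact $C^1$ disks $D(b)\subset W^u(b)$, centered at $b$ and of a fixed radius, such that $|D\phi_{-t}\xi|\leq Ce^{-\chi t}|\xi|$ for $t\geq0$ and $\xi$ tangent to $D(b)$. Here $C,\chi>0$ depend on the Pesin set.
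\item Given a null subset of $T^1M$, for almost every $v$ it meets $W^u(v)$ in a set of zero volume in $W^u(v)$.
\end{enumerate}

\section{Proofs of applications}\label{sec:appl}

\begin{proof}[Proof of Corollary~\ref{corB}]
All the listed manifolds are stably parallelizable. For homotopy spheres this is proved in \cite{KM63}. Lie groups are parallelizable, and a closed embedded hypersurface has trivial normal bundle. For a spin $4$-manifold the only obstruction is $p_1/2$, which vanishes with the signature.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{corC}]
Embed a finite $2$-complex with the given fundamental group in $\R^{n+1}$. Its codimension is at least three, so the boundary of a smooth regular neighborhood is connected and has the same fundamental group. Apply Corollary~\ref{corB} to this boundary.
\end{proof}

\section{Admissible metrics and a Jacobi estimate}\label{sec:jacobi}

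\subsection{Blocks}
Fix a smooth concave function $\rho$ on $[0,\infty)$ with $\rho(r)=r$ near $0$, $\rho'>0$ on $[0,r_0)$, and $\rho=\pi/2$ on $[r_0,\infty)$. Put $\ell=n\pi r_0$.

A \emph{block} is a rescaled copy of an open disk $\{r<r_*+1\}$ with a smooth metric $dr^2+f(r)^2d\theta^2$, where $\theta\in\R/2\pi\Z$ and $f'=k/4$ for $r\geq r_*$, with $k$ a positive integer. We use two kinds.
\begin{itemize}
\item In a \emph{saddle block}, $k=6$, $f''>0$ on $(0,r_*)$, and the curvature at the center is negative.
\item In a \emph{cap block}, $k$ is arbitrary, $f=\sin\rho$ on $[0,r_0+\ell]$, and $f''>0$ on $(r_0+\ell,r_*)$. The closed disk $\{r\leq r_0\}$ is the \emph{cap}. It is followed by a flat \emph{cylinder} of length $\ell$.
\end{itemize}
The closed disk $\{r\leq r_*\}$ is the \emph{core} of the block. The curvature is negative just inside the boundary of the core, and nonpositive outside the cap. The complement of the core is an annulus in the flat cone made of $k$ quadrants. We fix such an identification, and call the two directions parallel to the sides of the quadrants the \emph{axes}. Thus a vertex of a surface tiled by squares can be smoothed by replacing a small disk around it with a block.

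\begin{lemma}\label{lem:cap}
Let $\gamma$ be a unit speed geodesic of an unscaled cap block which meets the cap and is not its boundary circle. Let $c=f^2\theta'$ be its Clairaut constant and $a=\sqrt{1-c^2}$. Then $a>0$, and $\gamma$ crosses the cap in time at most $\pi r_0/a$. For any Jacobi field $J$, the value of $Q_J$ at the exit is at least its value at the entrance. If $J'=0$ at the entrance, then $|J|$ is the same at the entrance and at the exit.
\end{lemma}

\begin{proof}
Since $f<1$ inside the cap, $|c|<1$. In the cap the metric is $\kappa(\rho)^2d\rho^2+\sin^2\!\rho\,d\theta^2$, where $\kappa=1/\rho'$ is a nondecreasing function of $\rho$. Compare $\gamma$ with the half great circle on the round hemisphere that has the same constant $c=\sin\rho_0$. Let $\sigma$ be its arclength and $\omega$ its longitude. By Clairaut's relation, $dt=\kappa\,d\sigma$ and $d\theta=\kappa\,d\omega$. Moreover $\cos\rho=a\sin\sigma$ and $\tan\rho\cos\omega=\tan\rho_0$.

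Write $\kappa(\rho)=\bar\kappa(\cos\rho)$, so that $\bar\kappa$ is nonincreasing. The crossing time is
\[
2\int_0^{\pi/2}\bar\kappa(a\sin\sigma)\,d\sigma\leq 2\int_0^{\pi/2}\bar\kappa\Big(\frac{2a\sigma}{\pi}\Big)d\sigma\leq\frac\pi a\int_0^1\bar\kappa\leq\frac{\pi r_0}{a}.
\]
For $0<c<1$, the total change of $\theta$ is
\[
\Delta(c)=\int_{-\pi/2}^{\pi/2}\kappa\Big(\arctan\frac{\tan\rho_0}{\cos\omega}\Big)d\omega ,
\]
which is nondecreasing in $c$. The passage through the cap is the smooth map $(\theta,c)\mapsto(\theta+\Delta(c),c)$. By symmetry and continuity, $\Delta'\geq0$ on $(-1,1)$.

The tangential part of $J$ is affine, so it satisfies both assertions. The perpendicular part corresponds to a variation $(\delta\theta,\delta c)$ on the boundary circle, where $|J|=a|\delta\theta|$, $|J'|=|\delta c|/a$ and $Q_J=\delta\theta\,\delta c$. Hence $Q_J$ increases by $\Delta'(c)\,\delta c^2$, and $\delta\theta$ is unchanged if $\delta c=0$.
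\end{proof}

\subsection{Admissible manifolds}
A \emph{factor} of a Riemannian manifold $X$ is an open subset with an isometry to $F\times Y$, where $F$ is a block or an interval $(-\eps,\eps)$. We require $F'\times Y$ to be closed in $X$ for every compact $F'\subset F$. If $F$ is a block, the factor is a \emph{tube}. The core and the cap of a tube are the products of those of $F$ with $Y$. If $F$ is an interval, the factor is a \emph{collar} of the \emph{wall} $A=\{0\}\times Y$, and $t_A$ denotes the coordinate in $F$.

A family of factors is \emph{independent} if the intersection of any subfamily is isometric to a product $F_1\times\dots\times F_k\times Z$, possibly empty, whose first $k$ projections are the given maps to the $F_i$.

\begin{definition}
An \emph{admissible structure} on $X$ consists of a finite independent family of tubes $T_j=B_j\times Y_j$ and of a set of tangent lines at each point, called the \emph{axes}, with the following property. Every point has a neighborhood which is a Riemannian product of intervals and of open subsets of the blocks of the tubes containing that point. In this neighborhood the axes are the directions of the intervals together with the axes of the blocks, wherever the latter are defined.
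\end{definition}

Let $\Pi_j$ be the plane field on $T_j$ tangent to $B_j$. Each tangent space is the orthogonal sum of its axes and of the planes $\Pi_j$ of the cores containing the point. In an admissible manifold we consider only collars that are independent of the tubes and whose interval direction is an axis. Their walls inherit admissible structures.

\subsection{The estimate}
Let $M$ be a closed connected admissible $n$-manifold, and let $M^\circ$ be the complement of the caps. It is open and nonpositively curved.

\begin{proposition}\label{prop:mono}
\begin{enumerate}[label=(\alph*)]
\item $M^\circ$ is connected.
\item A geodesic either stays in one cap for all time, or lies in $M^\circ$ at arbitrarily large positive and negative times.
\item If $t_1<t_2$ and $\gamma(t_1),\gamma(t_2)\in M^\circ$, then $Q_J(t_2)\geq Q_J(t_1)$ for every Jacobi field $J$ along $\gamma$. Equality implies $|J(t_1)|=|J(t_2)|$.
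\end{enumerate}
\end{proposition}

\begin{proof}
(a) Join two points of $M^\circ$ by a path missing the submanifolds $\{r=0\}\times Y_j$, which have codimension two. Push the path radially out of one cap after another. By independence, the push in one tube does not change the projections to the other blocks.

(b) Suppose that $\gamma$ does not stay in one cap for all time. By Lemma~\ref{lem:cap}, each visit to a cap has a finite duration $d$. It is preceded by an interval of length at least $nd$ spent in the cylinder of the same tube, because $\ell=n\pi r_0$. For a given tube these intervals are disjoint, and a point lies in at most $n/2$ tubes. So the visits that begin in $[0,T]$ have total duration at most $T/2+O(1)$, and the visits cannot cover a half-line. The same holds in backward time.

(c) While $\gamma$ is in $T_j$, the component $J_j$ of $J$ in $\Pi_j$ is a Jacobi field of $B_j$. Let $J_*(t)$ be the component of $J(t)$ orthogonal to the planes of the caps containing $\gamma(t)$. By \eqref{eq:Q},
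\begin{equation}\label{eq:sum}
Q_J(t_2)-Q_J(t_1)=\int_{t_1}^{t_2}\big(|J_*'|^2-\langle R(J_*,\gamma')\gamma',J_*\rangle\big)dt+\sum_{\text{visits to caps}}\big[Q_{J_j}\big]_{\text{entrance}}^{\text{exit}} .
\end{equation}
All terms are nonnegative. In the case of equality $J_*'=0$, so each $J_j$ enters its cap with $J_j'=0$. The last assertion of Lemma~\ref{lem:cap} then gives $|J(t_1)|=|J(t_2)|$.
\end{proof}

A closed geodesic $\beta$ of period $L$ has \emph{rank one} if no nonzero perpendicular Jacobi field is parallel on $[0,L]$.

\section{Rounding the corners}\label{sec:round}

This section proves the following.

\begin{proposition}\label{prop:exist}
Every closed connected stably parallelizable manifold $M$ of dimension $n\geq2$ has an admissible metric with a closed geodesic of rank one contained in $M^\circ$.
\end{proposition}

\subsection{Two patches}
A \emph{patch} is an admissible metric on the square $(-1,1)^2$ which, outside a compact set, is Euclidean with the coordinate directions as axes. Let $\Gamma$ be the curve obtained from $\partial\{x\leq0,\ y\leq0\}$ by a smooth convex rounding of the corner near the origin.

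\begin{lemma}\label{lem:patch}
\begin{enumerate}[label=(\alph*)]
\item There is a patch in which $\Gamma$ is a wall. Near the boundary of the square its collar coordinate is $x$ or $y$.
\item There is a patch with a geodesic that agrees with the $x$-axis near both ends, misses the caps, and passes through a point of negative curvature.
\end{enumerate}
\end{lemma}

\begin{proof}
We start from the plane tiled by unit squares.

(a) Remove the interior of $[-3,3]^2$. Glue in a tiled strip $[0,4]\times[-1,1]$, attaching its ends to $\{-3\}\times[-1,1]$ and $[-1,1]\times\{-3\}$ so that the result is planar. Two holes remain, with perimeters $8$ and $20$. Fill them with $4$ and $10$ squares, arranged in a fan around a new vertex. The center line of the strip joins the two negative half-axes into a straight line with a flat collar. Smooth all singular vertices with small cap blocks. We have replaced a disk by a disk, so the new surface is diffeomorphic to the plane by a map that is the identity outside a compact set. We may choose this map so that, after rescaling, it takes the straight line to $\Gamma$.

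(b) Slit the plane along the edge from $O=(0,0)$ to $(0,1)$. Take a new square, glue two adjacent sides of it to the sides of the slit with their common corner at $O$, and glue its other two sides to each other. Do the same along the edge from $O$ to $(0,-1)$. The $x$-axis now has three squares on each side at $O$, and meets no other singular vertex. Smooth $O$ with a small saddle block and the other singular vertices with small cap blocks. By rotational symmetry, the two halves of the $x$-axis join into a geodesic through the center of the saddle block. Identify the surface with the plane and rescale as before.
\end{proof}

Suppose that an admissible manifold $X$ has a finite independent family of collars, two of which belong to walls $A$ and $B$. After narrowing, these two collars intersect in $(-\eps,\eps)^2\times Z$, with $\eps$ as small as we like. To \emph{insert a patch} is to replace the Euclidean metric on the square by a rescaled patch and to discard the collars of $A$ and $B$.

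Any other factor $F\times Y$ meets this region in a set $(-\eps,\eps)^2\times F\times Z'$. So it remains a factor, and only the metric of $Y$ changes. The blocks of the patch, multiplied by $Z$, are new tubes. They are disjoint from one another and independent of the remaining factors. Thus $X$ stays admissible and the remaining collars stay independent.

\begin{lemma}\label{lem:round}
Suppose that $A$ and $B$ bound closed domains $\Omega_A$ and $\Omega_B$, with $t_A$ and $t_B$ increasing outward. Let $C$ be the boundary of $\Omega_A\cap\Omega_B$ or of $\Omega_A\cup\Omega_B$, with the corner rounded inside $(-\eps,\eps)^2\times Z$ by a rescaled copy of $\Gamma$ or $-\Gamma$, respectively. After a patch is inserted, $C$ is a wall whose collar is independent of the remaining ones. Along the rounded part, $dt_C$ is a nontrivial nonnegative combination of $dt_A$ and $dt_B$.
\end{lemma}

\begin{proof}
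Use Lemma~\ref{lem:patch}(a), turned by $\pi$ in the case of a union. The collar of $C$ consists of the collar of $\pm\Gamma$ times $Z$, together with narrowed parts of the old collars. Each of these pieces is independent of the other factors. The last assertion holds because $\Gamma$ is convex.
\end{proof}

\subsection{A staircase}
By Hirsch's theorem \cite{Hi59}, $M$ immerses in $\R^{n+1}$, and the normal bundle is trivial because $M$ is orientable. So there is a local diffeomorphism $M\times(-1,1)\to\R^{n+1}$. We pull back the Euclidean metric and the coordinates $x_1,\dots,x_{n+1}$, and denote by $h$ the projection to $(-1,1)$.

For small $\lambda>0$, consider the lifts of the cubes of the lattice $\lambda\Z^{n+1}$ that meet $\{|h|\leq1/2\}$. They are embedded. Let $X$ be the interior of their union. It is admissible, with no tubes and with the coordinate directions as axes. For $c\notin\lambda\Z$, the set $\{x_i=c\}$ is a wall of $X$. Finitely many distinct walls of this kind have independent collars.

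Select the cubes $q$ whose centers $z_q$ satisfy $-1/4\leq h(z_q)\leq0$. Choose distinct numbers $\delta_q\in(0,\lambda/4)$ such that
\begin{equation}\label{eq:order}
h(z_{q'})<h(z_q)\quad\Longrightarrow\quad\delta_{q'}>\delta_q .
\end{equation}
Let $q^+$ be the cube concentric with $q$ of side $\lambda+2\delta_q$, and let $\Omega=\bigcup q^+$. The faces of the cubes $q^+$ lie on distinct walls. The set $\Omega$ contains $\{h=-1/8\}$ and misses $\{h=1/8\}$. The part $\partial^+\Omega$ of its boundary between these two levels lies in $\{|h|=O(\lambda)\}$.

Call a wall $A$ \emph{active} at $x$ if $x$ is a limit of points of $\partial^+\Omega$ lying on $A$ and on no other wall. For each $A$, the set of such $x$ is compact.

\begin{lemma}\label{lem:field}
For small $\lambda$ there is a vector field $V$ on $X$ with $Vh>0$ such that
\begin{equation}\label{eq:out}
Vt_A>0\ \text{ at $x$ whenever $A$ is active at $x$,}
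\end{equation}
where the collar coordinates increase out of the cubes.
\end{lemma}

\begin{proof}
The conditions are convex, and a wall that is inactive at a point is inactive nearby. So it suffices to find one suitable vector at each $x\in\partial^+\Omega$. Choose $i$ for which $|\partial_ih(x)|$ is largest, and assume by symmetry that $\partial_ih(x)>0$. For small $\lambda$, we have $\partial_i h>0$ on all cubes within two lattice steps of $x$.

Suppose that $x$ lies on the face of some $q^+$ with outward normal $-e_i$. Then $q'=q-\lambda e_i$ is selected, and $\delta_{q'}>\delta_q$ by \eqref{eq:order}. So $x$ is interior to $(q')^+$, which is impossible. Hence no active wall at $x$ has outward normal $-e_i$. At most one wall passes through $x$ in each coordinate direction. We can therefore take $V=e_i+\eps\sum_{j\neq i}\pm e_j$, with suitable signs and small $\eps$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:exist}}
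Choose $x^0\in\partial^+\Omega$ lying on exactly one of the walls above and having no coordinate in $\lambda\Z$. We may assume that this wall is orthogonal to $e_{n+1}$. Add to our family the auxiliary walls
\[
H_i=\{x_i=x_i^0\},\qquad G_i=\{x_1=c_i\},\qquad 2\leq i\leq n,
\]
where the $c_i$ are distinct and close to $x_1^0$. Give all the walls narrow independent collars. The auxiliary walls are ignored when we speak of active walls.

\smallskip
\textbf{Step 1: rounding.} The cube $q^+$ is a component of an intersection of half-spaces. Apply Lemma~\ref{lem:round} to these half-spaces one at a time, and keep only the component corresponding to $q^+$. When all the cubes have been rounded, form their union, again one at a time and using Lemma~\ref{lem:round}. Each wall is used once. We continue to write $\Omega$ for the domain obtained at each stage.

We claim that \eqref{eq:out} persists if every patch is narrow enough. Consider a step that replaces $A$ and $B$ by $C$. Nothing changes outside $(-\eps,\eps)^2\times Z$. Let $x=(y,z)$ be a point of the new boundary inside this set, and let $x'=(0,z)$. The other walls, their collar coordinates and the domains they bound are all constant along the square. Hence any wall other than $C$ that is active at $x$ was active at $x'$. If $C$ is active at $x$, then both $A$ and $B$ were active at $x'$. By compactness, for small $\eps$ the inequalities \eqref{eq:out} at $x'$ hold at $x$ too. The last assertion of Lemma~\ref{lem:round} gives the inequality for $C$, and the claim follows.

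At the end, $\partial^+\Omega$ is a compact wall which $V$ crosses transversally outward. Every trajectory of $V$ from $\{h=-1/8\}$ to $\{h=1/8\}$ meets it exactly once. So it is diffeomorphic to $M$, and we identify the two. This gives $M$ an admissible metric, with independent walls $H_i\cap M$ and $G_i\cap M$. Every patch lies in at least two of the original collars of faces, so $M$ is still the original flat face near $x^0$.

\smallskip
\textbf{Step 2: the closed geodesic.} Let $\beta$ be the component of $M\cap H_2\cap\dots\cap H_n$ through $x^0$. It is a closed geodesic with a neighborhood $(-\eps,\eps)^{n-1}\times\beta$. By independence and a count of dimensions, it meets no tube. It crosses every $G_i$.

For each $i$, insert in $M$ the patch of Lemma~\ref{lem:patch}(b) along $G_i\cap H_i$, with the $x$-axis along $H_i$. These patches are disjoint, because the collars of the $G_i$ are. The curve $\beta$ becomes a closed geodesic that misses the caps. The normals to the $H_i$ continue through the patches as a parallel frame along $\beta$. In this frame $R(\cdot,\beta')\beta'$ is diagonal, and each diagonal entry is negative somewhere. So $\beta$ has rank one. \qed

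\section{Neutral Jacobi fields}\label{sec:neutral}

From now on $M$ is a closed connected admissible $n$-manifold.

\subsection{Splittings}
A \emph{splitting} at $x\in M$ is an orthogonal decomposition $E=(E_1,\dots,E_m)$ of $T_xM$ into nonzero subspaces, each of which is a sum of axes and of planes $\Pi_j$ of cores containing $x$. Let $P_i$ be the orthogonal projection to $E_i$. If $x\in T_j$, we say that $E$ \emph{separates} $\Pi_j$ when no $E_i$ contains $\Pi_j$. In that case $x$ is outside the core, and the two axes in $\Pi_j$ lie in different summands.

A splitting extends uniquely to a parallel family of splittings near $x$, and this family decomposes the metric as a product. Parallel transport along a path keeps $E$ a splitting until the path reaches a core whose plane is separated.

Call $v\in T^1M$ \emph{generic} if $\gamma_v$ is never tangent to the boundary of a core, does not stay in one core on a half-line, and has nonzero velocity along every axis at all times. Almost every $v$ is generic. Indeed, tangencies have codimension two, and the vanishing of a component persists on an interval of time. A geodesic of a block can stay in the core on a half-line only if it is constant or its Clairaut constant is that of a parallel of the cylinder.

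A Jacobi field is \emph{neutral} if $Q_J$ takes the same value at all times when $\gamma\in M^\circ$.

\begin{lemma}\label{lem:neutral}
For generic $v$ there is a parallel family of splittings along $\gamma_v$, with $m=m(v)$ summands, such that the neutral fields are exactly the linear combinations of $P_1\gamma_v',\dots,P_m\gamma_v'$. Moreover, $\dim E^u(v)=n-m(v)$ for almost every $v$.
\end{lemma}

\begin{proof}
A \emph{strand} is an axis, continued by parallel transport along $\gamma=\gamma_v$ over the maximal interval on which it remains an axis. Each passage through a core ends two strands and starts two. Take the equivalence relation generated by declaring these four equivalent. For each class, let $E_i(t)$ be the sum of its strands present at time $t$ and of the planes of its passages in progress. This is a parallel family of splittings, and the fields $P_i\gamma'$ are parallel Jacobi fields.

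Let $J$ be neutral. By \eqref{eq:sum}, the component of $J$ along a strand is constant, so it is a constant multiple $\alpha$ of the nonzero component of $\gamma'$. Each passage through a core begins in an annulus of negative curvature. There \eqref{eq:sum} forces $J_j$ to be parallel and tangent to the projection of $\gamma$ to $B_j$. So $J_j$ is a constant multiple of the projected velocity throughout the tube, and the four strands of the passage have the same $\alpha$. This proves the first assertion.

The span $N$ of the $P_i\gamma'$ is parallel and is annihilated by $R(\cdot,\gamma')\gamma'$. Jacobi fields with values in $N$ are affine. Those with values in $N^\perp$ form an invariant symplectic space of dimension $2(n-m)$, which contains no nonzero neutral field. By compactness, there is an interval with endpoints in $M^\circ$ over which $Q_J$ strictly increases for all nonzero $J$ in this space. By recurrence, almost every orbit has such intervals arbitrarily far in the future. Now apply Theorem~\ref{thm:W} to the first return of $\phi_1$ to $T^1M^\circ$. The induced cocycle is integrable by Kac's lemma, and every generic orbit meets $T^1M^\circ$.
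\end{proof}

\subsection{Flowing the summands separately}
Fix $m$. Let $\cT$ be the set of pairs $a=(v,E)$, where $v\in T_xM$ and $E$ is a splitting at $x$ with $m$ summands. It is a manifold, and $\cT\to TM$ is a local diffeomorphism with fibers of bounded cardinality. We give $\cT$ the lifted Liouville measure.

The functions $\frac12|P_iv|^2$ generate commuting Hamiltonian flows on $\cT$, and hence a local action $\psi_\tau$ of $\R^m$. It preserves the measure and each $|P_iv|$. Explicitly, $\psi_\tau a$ is the parallel transport of $(v,E)$ for unit time along the geodesic with initial velocity $\sum\tau_iP_iv$. It is defined as long as $E$ remains a splitting. The diagonal subgroup lifts the geodesic flow, and we denote it by $\phi_t$ as well. Let $\cA\subset\cT$ be the set of points whose $\phi$-orbit is defined for all time.

For $\eta\in\R^m$ and $T\geq1$, put
\[
S_{\eta,T}(v,E)=\Big(\sum_i(1+\eta_i/T)P_iv,\ E\Big).
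\]

\begin{lemma}\label{lem:twolines}
There is $\delta>0$ with the following property. Let $|v|\leq1$, $\max|\eta_i|\leq\delta$ and $S=S_{\eta,T}$. If both $a=(v,E)$ and $Sa$ lie in $\cA$, then $\psi_\eta\phi_Ta$ is defined and $S\psi_\eta\phi_Ta=\phi_TSa$.
\end{lemma}

\begin{proof}
For $s\in[0,1]$, let $\gamma_s$ be the geodesic of $S_{s\eta,T}a$. It suffices to show that $E$ remains a splitting along every $\gamma_s$ on $[0,T]$. For then $(t,s)\mapsto\psi_{t(1+s\eta/T)}a$ is an integral surface of the action, and its edge $t=T$ is the path $s\mapsto\psi_{s\eta}\phi_Ta$.

Otherwise let $t_0\leq T$ be the first time at which some $\gamma_{s_0}$ reaches a core, say that of $T_j$, whose plane is separated. For $t<t_0$ the vector $\partial_s\gamma_s(t)$ is the transport of $(t/T)\sum\eta_iP_iv$, so it has length at most $\delta$. If $\delta$ is small, all the points $\gamma_s(t_0)$ lie in $T_j$, and $\Pi_j$ is separated along all the $\gamma_s$ just before $t_0$.

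Project to $B_j$ and develop its flat annulus into the plane. The core then corresponds to a round disk $D$, whose radius $R$ depends only on $B_j$. The developed positions and velocities of the $\gamma_s$ at time $t_0$ have the form
\[
y_s=y_0+st_0e,\qquad w_s=w_0+se,\qquad |t_0e|\leq\delta,\quad |e|\leq\delta|w_0|,
\]
and $y_{s_0}\in\partial D$. Since $a,Sa\in\cA$, the lines $y_0+\R w_0$ and $y_1+\R w_1$ miss $D$. In particular $0<s_0<1$ and $w_0\wedge e\neq0$.

Let $d_0$ and $d_1$ be the signed distances to these two lines, oriented by $w_0$ and $w_1$. Since $w_0\wedge e=w_1\wedge e$, they have opposite signs at $y_{s_0}$, and therefore on all of $D$. So $|d_0-d_1|\geq2R$ at the center of $D$. On the other hand, $|d_0-d_1|\leq2\delta$ at $y_{s_0}$, and the gradient of $d_0-d_1$ has norm at most $2\delta$. Thus $2R\leq2\delta(1+R)$, which is false for small $\delta$.
\end{proof}

Let $\cT_0\subset\cT$ consist of the pairs in which $E$ separates the plane of no tube containing the base point. The part of $\cT_0$ with $|v|\leq1$ is compact, because the cores lie inside the open tubes. Let $\Lambda$ be the set of $a\in\cT_0$ with $|v|=1$ whose $\psi$-orbit is defined on all of $\R^m$ and stays in $\cT_0$. This set is compact and invariant. For $m=1$ it is $T^1M$.

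\begin{proposition}\label{prop:shift}
Almost every $a\in\cA$ with $|v|=1$ belongs to $\Lambda$.
\end{proposition}

\begin{proof}
Let $\cA_1=\cA\cap\{|v|\leq1\}$, which has finite measure. Fix $\eta$ with $\max|\eta_i|\leq\delta$. As $T\to\infty$, the maps $S=S_{\eta,T}$ tend to the identity. Hence the part of $\cA\,\triangle\,S^{-1}\cA$ in $\{|v|\leq1\}$ has measure $o(1)$.

The map $\phi_T$ preserves $\cA_1$ and its measure. By Lemma~\ref{lem:twolines}, for all $b\in\cA_1$ outside a set of measure $o(1)$, the point $\psi_\eta b$ is defined and lies in $S^{-1}\cA$. Since $\psi_\eta$ preserves the measure, it follows that $\psi_\eta b$ is defined and lies in $\cA_1$ for almost every $b\in\cA_1$.

By iteration, for almost every $b\in\cA_1$ every finite composition of maps $\psi_\tau$ with rational $\tau$ is defined at $b$. We may also assume that each resulting point $b'=(v',E')$ has nonzero velocity along all axes.

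Suppose that such an $E'$ separates some $\Pi_j$. The two axes of $\Pi_j$ lie in different summands, so the projection of $\sum\tau_iP_iv'$ to $\Pi_j$ takes every value as $\tau$ varies. For some rational $\tau$, the corresponding geodesic enters the core of $T_j$ within unit time. Then $\psi_\tau b'$ is undefined, a contradiction.

So all the points $b'$ lie in $\cT_0$. By compactness, the whole orbit of $b$ is defined and lies in $\cT_0$. This conclusion is invariant under rescaling $v$, so it holds almost everywhere on $\{|v|=1\}$.
\end{proof}

\section{Lifting paths to unstable leaves}\label{sec:leaves}

Fix $m$ such that $\{m(v)=m\}$ has positive measure. In this section $a=(v,E)$ is a typical point of $\cT$ for which $v$ is generic and $E$ is the splitting of Lemma~\ref{lem:neutral}. Then $a\in\Lambda$ by Proposition~\ref{prop:shift}, $\dim W^u(v)=n-m$, and every $P_iv$ is nonzero. If $m=n$, then $W^u(v)$ is a point.

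\begin{lemma}\label{lem:inLambda}
For almost every such $a$, the manifold $W^u(v)$ lifts to a manifold $W^u(a)\subset\Lambda$ through $a$.
\end{lemma}

\begin{proof}
Since $\Lambda$ is compact, a small disk around $v$ in $W^u(v)$ lifts to a disk through $a$ whose backward orbits are defined and converge to $\Lambda$. By Poincar\'e recurrence, the unit vectors of $\cT\setminus\Lambda$ whose backward orbits converge to $\Lambda$ form a null set. By (P2), almost every point of the lifted disk lies in $\Lambda$. As $\Lambda$ is closed, the whole disk does. Finally, $W^u(v)$ is exhausted by the forward images of such disks, taken at the backward returns of $v$ to a Pesin set.
\end{proof}

Define
\[
\Psi\colon W^u(a)\times\R^m\to\Lambda,\qquad\Psi(w,\tau)=\psi_\tau w,
\]
and let $\Phi$ be the composition of $\Psi$ with the projection to $M$. The speeds $|P_iv|$ are constant on the image of $\Psi$.

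\begin{lemma}\label{lem:graph}
The map $\Phi$ is a local diffeomorphism over $M^\circ$. There the image of $D\Psi$ is the graph $J'(0)=UJ(0)$ of a symmetric operator $U\geq0$. These operators are uniformly bounded over each compact subset of $M^\circ$.
\end{lemma}

\begin{proof}
The map $\psi_\tau$ commutes with $\phi_t$ and has bounded derivative on $\Lambda$. So the image of $D\Psi$ consists of the Jacobi fields
\begin{equation}\label{eq:decomp}
J=J^u+\sum_i\alpha_iP_i\gamma',
\end{equation}
where $J^u$ and its derivative tend to zero as $t\to-\infty$, and $\alpha$ is the variation of $\tau$. All Wronskians of such fields vanish. In particular $\langle J^u,P_i\gamma'\rangle$ is constant, and hence zero. It follows that $D\Psi$ is injective.

We have $Q_J(t)\to0$ as $t\to-\infty$. By Proposition~\ref{prop:mono}(b) and (c), $Q_J(t)\geq0$ whenever $\gamma(t)\in M^\circ$. Suppose that $\gamma(0)\in M^\circ$ and $J(0)=0$. Then $Q_J$ vanishes on a short interval ending at $0$, so $J'(0)=0$ by \eqref{eq:Q}, and $J=0$. This proves the first two assertions. The bound follows from Fact~\ref{fact:riccati}.
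\end{proof}

\begin{proposition}\label{prop:lift}
For almost every $a$, every smooth path $p\colon[0,1]\to M^\circ$ has a lift under $\Phi$ starting at any given preimage of $p(0)$.
\end{proposition}

\begin{proof}
Suppose that a lift $(w(s),\tau(s))$ exists on $[0,s_0)$. We must show that it converges as $s\to s_0$. The decomposition \eqref{eq:decomp} is orthogonal and $J(0)=p'(s)$. Together with the bound on $U$, this shows that $\tau'$ is bounded, and then that $w'$ is bounded. So $\tau(s)\to\tau_0$ and $w(s)\to w_0\in\Lambda$. It remains to prove convergence within $W^u(a)$, and we may assume $m<n$.

The geodesic of $w_0$ does not stay in one cap for all time. Otherwise the same would be true of $\psi_{\tau_0}w_0$, since the plane of that cap lies in one summand. But $\psi_{\tau_0}w_0$ is based at $p(s_0)\in M^\circ$. Hence $\phi_{t}w_0$ is based in $M^\circ$ for some $t$. Apply $\phi_t$, project to $T^1M$, and discard an initial part of the curve. After renaming $\phi_tv$ as $v$, we have a curve $c\colon[s_1,s_0)\to W^u(v)$ of bounded speed lying over $M^\circ$.

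At a typical point $b$ over $M^\circ$, the form $Q$ is positive definite on $E^u(b)$. Indeed, it is nonnegative there, and if $Q(\xi)=0$, then Proposition~\ref{prop:mono}(c) shows that $|J|$ does not decay unless $J=0$. By subdividing the Pesin sets and shrinking their disks, we may therefore assume the following. There are times $t_k\to\infty$ at which $\phi_{-t_k}v$ lies in a fixed Pesin set. The disks $D_k=D(\phi_{-t_k}v)$ have a common radius $r$ and lie over $M^\circ$. Their tangent vectors satisfy $Q(\xi)\geq c_0|\xi|^2$ with $c_0>0$. After thinning out the sequence, $D\phi_{t_k-t_{k'}}$ contracts the tangent vectors of $D_k$ by a factor of at least $2$ whenever $k'>k$.

Put $\xi_k(s)=D\phi_{-t_k}c'(s)$, and let $I(s)$ be the set of $k$ for which $\phi_{-t_k}c(s)\in D_k$. For the smallest $k\in I(s)$, Proposition~\ref{prop:mono}(c) gives
\[
c_0|\xi_k(s)|^2\leq Q(\xi_k(s))\leq Q(c'(s))\leq|c'(s)|^2 .
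\]
Along the later elements of $I(s)$ the norms decrease geometrically. Thus
\[
\sum_{k\in I(s)}|\xi_k(s)|\leq C_1
\]
with $C_1$ independent of $s$. Integrating in $s$, we see that the lengths of the parts of the curves $\phi_{-t_k}c$ inside $D_k$ have a finite sum.

For large $k$, the curve $\phi_{-t_k}c$ starts within $r/2$ of the center of $D_k$. If it leaves $D_k$, it contributes at least $r/2$ to this sum. So for some $k$ it stays in the compact disk $D_k$, where it has finite length and converges. Hence $w(s)$ converges in $W^u(a)$.
\end{proof}

\section{The Bernoulli property}\label{sec:final}

\begin{theorem}\label{thm:criterion}
Let $M$ be a closed connected admissible manifold of dimension $n\geq2$ with a closed geodesic $\beta\subset M^\circ$ of rank one. Then the geodesic flow is Bernoulli, and its transverse Lyapunov exponents are nonzero almost everywhere.
\end{theorem}

\begin{proof}
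Let $L$ be the period of $\beta$. By \eqref{eq:Q}, the increase of $Q_J$ over a period is a positive definite form on perpendicular Jacobi fields along $\beta$. So there are $\eps>0$ and a connected neighborhood $\cU$ of $\beta'(0)$ in $T^1M$ with the following property. For $u\in\cU$, the segment $\gamma_u[-L,L]$ lies in $M^\circ$, and perpendicular fields based at $u$ satisfy
\begin{equation}\label{eq:strict}
Q(D\phi_L\xi)-Q(\xi)\geq\eps|\xi|^2,\qquad Q(\xi)-Q(D\phi_{-L}\xi)\geq\eps|\xi|^2 .
\end{equation}

\smallskip
\textbf{Step 1: almost every leaf approaches $\pm\beta'$.} Let $a$ be a typical point as in Section~\ref{sec:leaves}. Its geodesic meets $M^\circ$, which is connected. By Proposition~\ref{prop:lift}, we can lift a path leading to $\beta(0)$, and then lift $\beta|_{[0,\infty)}$. This gives a unit vector field $u(s)$ along $\beta$, with values in the projection to $T^1M$ of the image of $\Psi$. By Lemma~\ref{lem:graph},
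\[
\nabla_{\beta'}u=U_s\beta',\qquad 0\leq U_s\leq C .
\]
The function $g=\langle u,\beta'\rangle$ takes values in $[-1,1]$ and satisfies
\[
g'=\langle U_s\beta',\beta'\rangle\geq C^{-1}|\nabla_{\beta'}u|^2 .
\]
So $g'$ and $|\nabla_{\beta'}u|^2$ are integrable. Along a subsequence of integers $k$, the fields $u(\cdot+kL)$ converge on $[0,L]$ to a parallel unit field $u_\infty$, and $g'(s+kL)\to0$ for almost every $s\in[0,L]$.

Fix such an $s$, and let $d>0$ be smaller than the distance from $\beta$ to the caps. Along the geodesic $\gamma_k$ of $u(s+kL)$, take the Jacobi field with $J_k(0)=\beta'(s)$ and $J_k'(0)=U_{s+kL}\beta'(s)$. It has the form \eqref{eq:decomp}, so $Q_{J_k}(-d)\geq0$. Hence
\[
\int_{-d}^0\big(|J_k'|^2-\langle R(J_k,\gamma_k')\gamma_k',J_k\rangle\big)dt\leq Q_{J_k}(0)=g'(s+kL)\longrightarrow0 .
\]
The initial data of $\gamma_k$ and $J_k$ converge, and both terms of the integrand are nonnegative. In the limit we obtain $\langle R(\beta',u_\infty)u_\infty,\beta'\rangle=0$ at $s$, and by continuity on all of $[0,L]$.

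Since $R(\cdot,\beta')\beta'$ is negative semidefinite, $u_\infty$ is a parallel Jacobi field along $\beta$. The rank one assumption gives $u_\infty=\pm\beta'$. As $g$ is nondecreasing, the minus sign occurs only when $g\equiv-1$. We conclude that
\begin{equation}\label{eq:alt}
u(kL)\in\cU\ \text{ for some $k$,}\qquad\text{or}\qquad u\equiv-\beta'.
\end{equation}

\smallskip
\textbf{Step 2: the exponents are nonzero.} Suppose that $m\geq2$. All the speeds $|P_iv|$ are nonzero on the image of $\Psi$. So along the geodesic of any point of this image, $P_1\gamma'-|P_1v|^2\gamma'$ is a nonzero perpendicular parallel Jacobi field. This contradicts \eqref{eq:strict} in the first case of \eqref{eq:alt}, and the rank one assumption in the second. Hence $m(v)=1$ almost everywhere. By Lemma~\ref{lem:neutral} and symplectic symmetry, there are $n-1$ positive and $n-1$ negative exponents.

\smallskip
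\textbf{Step 3: ergodicity.} The hypotheses of Theorem~\ref{thm:KB}(a) hold for $\cU$, by Proposition~\ref{prop:mono}(c), \eqref{eq:strict} and recurrence. So the open invariant set $\cU'=\bigcup_t\phi_t\cU$ is, up to a null set, one ergodic component.

Since $m=1$, the image of $\Psi$ is $\bigcup_t\phi_tW^u(v)$. In the second case of \eqref{eq:alt}, the orbit of $v$ is backward asymptotic to the periodic orbit of $-\beta'(0)$. By recurrence, this happens only for a null set of $v$. Thus $W^u(v)$ meets $\cU'$ for almost every $v$.

Let $F$ be the upper limit of the backward time averages of a continuous function. It is constant on each unstable manifold, and it equals a constant $F_0$ almost everywhere on $\cU'$. By (P2), for almost every $v$ the nonempty open subset $W^u(v)\cap\cU'$ of $W^u(v)$ contains a point where $F=F_0$. So $F=F_0$ almost everywhere, and the flow is ergodic. By Theorem~\ref{thm:KB}(b), it is Bernoulli.
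\end{proof}

\begin{theorem}[Theorem~\ref{thmA}]\label{thm:main}
Every closed connected stably parallelizable manifold of dimension $n\geq2$ has a $C^\infty$ Riemannian metric whose geodesic flow is Bernoulli and has nonzero transverse Lyapunov exponents almost everywhere.
\end{theorem}

\begin{proof}
Apply Theorem~\ref{thm:criterion} to the metric of Proposition~\ref{prop:exist}.
\end{proof}

\end{document}
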